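\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{Non-universal critical behavior of multi-particle DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At its critical density, multi-particle Diffusion Limited Aggregation (MDLA) on $\Z$ grows like $t^{2/3}$. We determine the critical behavior on every periodic one-dimensional network, a class that contains strips, cylinders and symmetric finite-range walks on $\Z$, and find that this exponent is not universal. The behavior is decided by one real number $\delta$, computed from ordinary DLA on the network. For $\delta>0$ the growth is of order $t^{2/3}$, and the scaling limit is the inverse of an integrated Bessel process of dimension $\delta$. For $-1\le\delta\le0$ the growth is $t^{(2-\delta)/3+o(1)}$. For $\delta<-1$ it is linear, so the phase transition is discontinuous. All three regimes occur for simple random walks on planar periodic graphs.

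The proof follows the expected number of particles missing in front of the aggregate. An exact identity gives its drift, and a deterministic entropy inequality shows that the density profile is close to a traveling wave whenever this number is large and varies slowly.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Multi-particle Diffusion Limited Aggregation (MDLA) is a growth model in which an aggregate is fed by a cloud of independent random walkers. It arose in physics \cite{Voss} as a finite-density version of the DLA of Witten and Sander \cite{WS}. On $\Z$ it has a phase transition at density one. Kesten and Sidoravicius \cite{KS} proved that the aggregate grows like $t^{1/2}$ below this density, and Sly \cite{Sly} proved that it grows linearly above it. For the critical density, the exponent $2/3$ was predicted in \cite{Sly,SR}. Elboim, Nam and Sly \cite{ENS} established it, together with a scaling limit.

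On $\Z$ the aggregate is an interval, so none of the geometry of DLA is visible. We ask what happens at criticality when the aggregate can branch and leave holes, while the underlying graph stays one-dimensional at large scales. One might expect the exponent $2/3$ to survive. It need not, and even the order of the transition can change.

A \emph{periodic network} has vertex set $\Z\times F$ with $F$ finite, together with masses $m(x)>0$ and conductances $c_{xy}=c_{yx}\ge0$ that are invariant under translations. We call the sets $\{k\}\times F$ \emph{layers} and write $\ell(x)$ for the layer of $x$. We assume that the network and each layer are connected, and that edges join only equal or consecutive layers. Examples are the products $\Z\times G$ with $G$ finite and connected, and the irreducible symmetric finite-range walks on $\Z$, after grouping consecutive sites into layers.

Particles jump independently from $x$ to $y$ at rate $c_{xy}/m(x)$. Simple random walk on a graph corresponds to unit conductances and $m=\deg$. Initially the aggregate is $\{\ell\le0\}$, and the other vertices hold independent $\mathrm{Poisson}(\lambda m(x))$ numbers of particles. When a particle at $x$ tries to jump into the aggregate, $x$ is attached and all particles at $x$ are frozen. Let $X_t$ be the rightmost layer meeting the aggregate, and let $T(x)$ be the time at which it reaches $x$. It advances at a bounded rate, so $X_t=O(t)$. We say that the growth is \emph{linear} if $\E\,T(x)\le Cx$ for all $x\ge1$.

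\begin{theorem}\label{thm:main}
For every periodic network, let $\lambda_c>0$, $\kappa>0$ and $\delta\in\mathbb R$ be the constants defined in \eqref{eq:constants} in terms of ordinary DLA on the network. If $\lambda<\lambda_c$ then $X_t=O(\sqrt t)$ almost surely, and if $\lambda>\lambda_c$ the growth is linear. At $\lambda=\lambda_c$ the following holds.
\begin{enumerate}
\item If $\delta>0$, let $\rho$ be the Bessel process of dimension $\delta$ started from $0$. Then, in the locally uniform topology,
\[
\big\{t^{-2/3}X_{st}\big\}_{s\ge0}\overset{d}{\longrightarrow}\Big\{\inf\Big\{x:\kappa\int_0^x\rho_y\,dy>s\Big\}\Big\}_{s\ge0},\qquad t\to\infty .
\]
\item If $-1\le\delta\le0$, then $\log X_t/\log t\to(2-\delta)/3$ in probability.
\item If $\delta<-1$, the growth is linear.
\end{enumerate}
\end{theorem}

For simple random walk on $\Z$ the constants are $\lambda_c=1$, $\kappa=2$ and $\delta=3$. The speed of the limit is then $Z=1/(2\rho)$. By It\^o's formula, $\frac13Z^{-3/2}$ is a Bessel process of dimension $8/3$ as a function of time. Thus part (1) recovers the theorem of \cite{ENS}, by a different proof. Our second result shows that parts (2) and (3) are not empty.

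\begin{theorem}\label{thm:examples}
Every $\delta\le1$ is attained by some periodic network. The values attained by simple random walks on planar periodic graphs are dense in $(-\infty,1]$.
\end{theorem}

Hence every exponent in $[2/3,1]$ is the critical exponent of some network. Moreover, there are planar periodic graphs on which the aggregate has zero speed at all densities below $\lambda_c$ and positive speed at $\lambda_c$.

The reason is a change in the sign of friction. On $\Z$, a faster front freezes more particles per site, and this slows it down. On other graphs, a faster front can make better use of the particles stored at shortcuts, and so need fewer particles per layer. This effect is of the same order as the noise, which is why it can move the exponent continuously.

\subsection{Related models}
The closest work is \cite{ENS}. It expands the speed to second order around a Poisson process and relies on stochastic monotonicity, which has no evident analogue once the aggregate can branch. We share its starting point, the conditional Poisson law attributed to Kurtz in \cite{KS} and exploited in \cite{Sly}.

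Dembo and Tsai \cite{DT} studied a frictionless front on $\Z$, which advances once for each absorbed particle. For Poisson initial data, its critical scaling limit is the inverse of the integrated positive part of a Brownian motion. Blore, Flynn and Hambly obtained the same limit off the lattice \cite{BFH1} and described subcritical fluctuations \cite{BFH2}. Mass balance arguments for the front appear in \cite{DT,SR,ENS}. Ordinary DLA on cylinders was studied in \cite{BY}, and as a Markov chain in \cite{KA}. Linear growth in higher dimensions is known at high density \cite{Sly,SS}.

Several of our tools are standard elsewhere: correctors for Markov chains, relative entropy as a Lyapunov functional, and the improvement of a linear bound from one scale to the next. The stability of traveling waves for the deterministic Stefan problem is treated in \cite{RX}. The power functions of Section~\ref{sec:multi} go back to Lamperti \cite{La}, and exponents like those in part (2) are known for sums of Lamperti chains \cite{HMW}.

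\subsection{Further directions and open problems}
The main conjecture on MDLA is that the growth on $\Z^d$, $d\ge2$, is linear at every density. This paper does not settle it, and our estimates are not uniform in the width of the network.

We do not know whether $\delta>0$ for all vertex-transitive networks, or how $\delta$ behaves on wide cylinders. For $-1<\delta<0$ we conjecture that the scaling limit is the inverse of a stable subordinator, and that the speed is of order $(\lambda-\lambda_c)^{1+\delta}$ as $\lambda\searrow\lambda_c$.

\section{The deficit and proof outline}\label{sec:outline}

Let $W$ be the walk of one particle and $\cL$ its generator. Let $h$ be a harmonic function that increases by one under translation by one layer, so that $h-\ell$ is bounded. Let $\bar m$ be the mass of a layer and $\bar c$ the current of $h$ between consecutive layers. Equivalently, $\bar c=\sum c_e(\nabla h)^2$, summed over one period. By rescaling $m$, $\lambda$ and time we assume $\bar m=\bar c=1$, except in \eqref{eq:constants} and Section~\ref{sec:examples}.

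Constants $c,C$ may depend on the network and on $\lambda$. Green functions are normalized as voltages: $G_\Omega(\cdot,y)$ is bounded, vanishes off $\Omega$, and satisfies $-m\cL G_\Omega(\cdot,y)=\mathbf 1_y$ on $\Omega$. We use the usual one-dimensional estimates that follow from the martingale $h(W)$. For $\ell(y),\ell(z)\ge1$,
\begin{equation}\label{eq:walk}
\PP_z\big(\ell(W_r)>0\ \ \forall r\le t\big)\asymp 1\wedge\frac{\ell(z)}{\sqrt t},\qquad G_{\{\ell>0\}}(y,z)\asymp\ell(y)\wedge\ell(z).
\end{equation}
Also, $W$ moves $a$ layers by time $t$ with probability at most $C\exp(-c\min(a^2/t,a))$.

\subsection{The conditional density}
Let $\Omega_t$ be the infinite component of the complement of the aggregate. Attachments outside $\Omega_t$ affect neither $\Omega_t$ nor $X_t$, so we ignore them. Attaching $x$ turns $\Omega$ into $\Omega^x$, the infinite component of $\Omega\setminus\{x\}$. Write $c_\Omega(x)=\sum_{y\notin\Omega}c_{xy}$ and $j(z)=(\ell(z)-X)_+$. The \emph{width} $w$ is the number of layers $k\le X$ that meet $\Omega$. The front is \emph{flat} if $w=0$. With the history of the aggregate held fixed, set
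\begin{equation}\label{eq:u}
u_t(z)=\PP_z\big(W_r\in\Omega_{t-r}\text{ for all }r\le t\big),\qquad f_t=1-u_t .
\end{equation}

\begin{prop}
Given $(\Omega_s)_{s\le t}$, the particle numbers in $\Omega_t$ are independent Poisson variables with means $\lambda m(z)u_t(z)$. Thus $x\in\Omega_t$ is attached at rate $\lambda c_{\Omega_t}(x)u_t(x)$.
\end{prop}

\begin{proof}
This is the argument of \cite{KS,Sly}. The free trajectories form a Poisson process. Adding or deleting trajectories that lie in $\Omega_s$ at every time $s\le t$ does not change the history. Given the history, these trajectories therefore form a Poisson process with the restricted intensity. Reversibility gives \eqref{eq:u}.
\end{proof}

Between attachments, $\partial_tu=\cL u$ on $\Omega$. Put $\mu=-m\cL u$ on $\Omega$. The \emph{deficit} $D$, the \emph{flux} $J$ and the currents $I_k$ are
\[
D=\sum_{z\in\Omega}m(z)f(z),\qquad J=\sum_{x\in\Omega}c_\Omega(x)u(x)=\mu(\Omega),\qquad I_k=\mu(\{\ell>k\}).
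\]
Between attachments $\dot D=J$, and at an attachment $D$ drops by at most $m(\Omega\setminus\Omega^x)$. In the clock $\lambda\int J\,dt$, the attachments form a Poisson process of rate one. We also write $\|u\|=\sup_z u(z)/(1+j(z))$.

\begin{lem}\label{lem:pot}
\begin{enumerate}
\item[(a)] The function $u$ decreases in time, so $\mu\ge0$. We have $u(z)\le Cu(z')$ if $z,z'\in\Omega$ are adjacent, or if $X<\ell(z)\le\ell(z')$.
\item[(b)] For $z\in\Omega$, we have $c\,j(z)I_{\ell(z)}\le u(z)\le C(1+j(z))J$.
\item[(c)] We have $J\ge c/(1+D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Monotonicity follows from \eqref{eq:u}. Hence $u$ is superharmonic on $\Omega$, which gives the bound for adjacent vertices. The values of $u$ on a layer beyond $X$ are then comparable, and the minimum principle completes (a).

By recurrence, $u=\sum_yG_\Omega(\cdot,y)\mu(y)$. Every layer up to $X$ is connected and meets $\Omega^c$. Bounding an effective resistance therefore gives $G_\Omega(z,y)\le G_\Omega(z,z)\le C(1+j(z))$. By \eqref{eq:walk}, $G_\Omega(z,y)\ge c\,(j(z)\wedge j(y))$. This proves (b). By (b), $f\ge1/2$ on the first $c/J-1$ layers beyond $X$, which gives (c).
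\end{proof}

\begin{lem}\label{lem:renew}
From any stopping time, with conditional probability at least $c$, the front becomes flat at level $X+1$ before a vertex of layer $X+2$ is attached.
\end{lem}

\begin{proof}
Until one of these two things happens, $\Omega$ contains layer $X+2$ and a vertex of layer $X+1$ adjacent to it. From this vertex, follow a path inside layers $X$ and $X+1$ until it first meets $\Omega^c$. By Lemma~\ref{lem:pot}(a), the last vertex of the path in $\Omega$ has attachment rate at least $c$ times the total rate in layer $X+2$. At most $2|F|$ attachments in layers $X$ and $X+1$ are needed.
\end{proof}

The \emph{renewal times} are time $0$ and the attachments after which the front is flat. They split the process into \emph{cycles}. By Lemma~\ref{lem:renew}, the advance $\xi\ge1$ of a cycle has exponential tails, uniformly in the past. A cycle has at most $|F|\xi$ attachments, so the same holds for $\int J\,dt$ over the cycle.

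\subsection{Ordinary DLA and the dimension}
A bounded function that is harmonic beyond some layer converges exponentially fast to a constant. Indeed, the hitting distributions of a layer from the vertices of the next layer are mutually comparable. Let
\[
h_\Omega(z)=\lim_{\ell(y)\to\infty}G_\Omega(z,y)=h(z)-\E_z\,h(W\text{ at its first visit to }\Omega^c).
\]
Then $h_\Omega\le C(1+j)$, and $h_\Omega=h-X+O(1+w)$ on $\Omega$. Ordinary DLA is the Markov chain that attaches $x$ with probability $\omega_\Omega(x)=c_\Omega(x)h_\Omega(x)$. Lemma~\ref{lem:renew} holds for it with the same proof, and its cycles are i.i.d.

Let $\nu$ be the mean number of steps in a DLA cycle, divided by the mean advance. Let $\phi(\Omega,x)$ be translation invariant and bounded by a polynomial in $w$. We write $\langle\phi\rangle$ for the mean of its sum over a cycle, divided by the mean number of steps. Let $\psi(\Omega)$ be the expected sum of $\phi-\langle\phi\rangle$ from $\Omega$ until the front is flat, with $\psi=0$ for flat fronts. It is bounded by a polynomial in $w$, and
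\begin{equation}\label{eq:poisson}
\hat\phi(\Omega,x)=\phi(\Omega,x)-\langle\phi\rangle+\psi(\Omega^x)-\psi(\Omega)\quad\text{satisfies}\quad\sum_x\omega_\Omega(x)\hat\phi(\Omega,x)=0 .
\end{equation}

Next we measure how useful an attachment is. Let $\theta\ge0$ be the number of DLA steps from $\Omega$ until the front is flat, and put
\[
\Theta(\Omega)=\E_\Omega[\nu X_\theta-\theta],\qquad V(\Omega,x)=\Theta(\Omega^x)-\Theta(\Omega),\qquad U_\Omega(z)=\sum_xG_\Omega(z,x)c_\Omega(x)V(\Omega,x).
\]
We call $V$ the \emph{value} of the attachment. Then $U_\Omega(z)$ is the expected value of the attachment made by a particle released at $z$. Conditioning on the first step gives $\sum_x\omega_\Omega(x)V(\Omega,x)=1$; for a flat front this is the definition of $\nu$. Hence
\begin{equation}\label{eq:U}
|V|\le C(1+w),\qquad |U_\Omega(z)-1|\le C(1+w)e^{-cj(z)}\quad(z\in\Omega).
\end{equation}
Define
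\[
\sigma^2=\langle V^2\rangle,\qquad \beta=\langle\phi_0\rangle,\qquad \phi_0(\Omega,x)=\sum_{z\in\Omega}m(z)h_\Omega(z)\big(U_\Omega(z)-U_{\Omega^x}(z)\big).
\]
In the original units, with $h_\Omega$ always of slope one per layer, the constants of Theorem~\ref{thm:main} are
\begin{equation}\label{eq:constants}
\lambda_c=\frac{\nu}{\bar m},\qquad \kappa=\frac{\sigma\,\bar m}{\bar c\sqrt\nu},\qquad \delta=1+\frac{2\nu^2\beta}{\bar m\,\sigma^2}.
\end{equation}

\subsection{An identity for the deficit}
Return to MDLA. Let $\cM$ be the sum of $V$ over the attachments, minus its compensator. For an attachment at $x$, with $u$ taken just before it, set
\begin{equation}\label{eq:b}
b=\sum_{z\in\Omega}m(z)u(z)\big(U_\Omega(z)-U_{\Omega^x}(z)\big),\qquad\text{so that}\quad|b|\le C(1+w)^2\|u\| .
\end{equation}

\begin{lem}\label{lem:identity}
If the front is flat at times $s<t$, then, summing over the attachments in between,
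\[
D_t-D_s=\Big(\frac\nu\lambda-1\Big)(X_t-X_s)-\frac{\cM_t-\cM_s}{\lambda}+\sum b+O(J_s+J_t).
\]
\end{lem}

\begin{proof}
Let $Y=\sum_\Omega m(1-uU_\Omega)$. For a flat front, $Y=D+O(J)$ by \eqref{eq:U} and Lemma~\ref{lem:pot}(b). Between attachments, the symmetry of $G_\Omega$ gives
\[
\dot Y=\sum_z\mu(z)U_\Omega(z)=\sum_xc_\Omega(x)u(x)V(\Omega,x).
\]
The integral of this is $\lambda^{-1}(\sum V-\cM_t+\cM_s)$. At an attachment, $Y$ jumps by $b-m(\Omega\setminus\Omega^x)$. Finally, $\sum V=\nu(X_t-X_s)$ and $\sum m(\Omega\setminus\Omega^x)=X_t-X_s$.
\end{proof}

Consider a cycle run from a stopping time at which the front is flat and the flux is $J_0\le C$. By Lemma~\ref{lem:pot}(a,b), $\|u\|\le C(1+\xi)J_0$ throughout. Writing $\Delta$ for increments, we get
\begin{equation}\label{eq:cycle}
\E[\Delta D]=\Big(\frac\nu\lambda-1\Big)\E[\xi]+O(J_0).
\end{equation}

\subsection{Proof outline}
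Let $\lambda=\nu$. When $D$ is large, we expect the profile to be close to the traveling wave $f=e^{-j/D}$, which moves at speed $1/D$. Near the front, this means $u\approx h_\Omega/D$. By Lemma~\ref{lem:identity}, $D$ then has variance $\kappa^2$ and drift $\nu\beta/D=(\delta-1)\kappa^2/(2D)$ per layer. These are the coefficients of $\kappa\rho$, and the elapsed time is $\int D\,dX$. If $\delta<0$, the deficit keeps returning to values of order one. An excursion reaches height $L$ with probability about $L^{\delta-2}$ and then lasts for time $L^3$. This explains the three regimes.

The difficulty is that the front also passes through fast phases, where none of these approximations apply. Section~\ref{sec:apriori} shows that, even then, $D$ cannot increase linearly. Section~\ref{sec:reg} shows deterministically that a nearly constant deficit forces the profile to be nearly exponential. Section~\ref{sec:moments} computes the increments of $D$ from such a profile, and Section~\ref{sec:multi} combines these facts.

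We use the following conventions. Given a renewal time and a large scale $L$, we look only at the next $L^2$ layers. An event holds \emph{with overwhelming probability} (w.o.p.) if its conditional probability is at least $1-C_AL^{-A}$ for every $A$, uniformly in the past. The symbol $\Lambda$ denotes a power of $\log L$ that may change from line to line. W.o.p.,
\begin{equation}\label{eq:typical}
\begin{gathered}
\text{every cycle has }\xi+\textstyle\int J\le\log^2L,\text{ and}\\
\text{every time interval contains at most }2\lambda\textstyle\int J+\log^2L\text{ attachments.}
\end{gathered}
\end{equation}
Freedman's inequality \cite{Fr} states that a martingale with jumps at most $a$ and predictable quadratic variation at most $v$ exceeds $y$ with probability at most $\exp(-y^2/(2v+2ay))$. Consequently, w.o.p., a sum over the attachments in $N$ layers of terms bounded by $\Lambda$ is within $\Lambda\sqrt N$ of its compensator. If the terms are nonnegative, it is also at most twice its compensator plus $\Lambda$.

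\section{A priori bounds on the deficit}\label{sec:apriori}

The tail of $f$ remembers past values of the deficit. We record the relevant ones in
\[
R_t=1\vee\sup\big\{D_s:\ s\le t,\ X_t-X_s\le D_s^{7/6}\big\}.
\]
Thus $R\ge D$, and a value $D_s$ is forgotten once the front has advanced by $D_s^{7/6}$ layers.

\begin{lem}\label{lem:tail}
The following bounds hold deterministically.
\begin{enumerate}
\item[(a)] If $K\ge1$ and $D\le K$ on $[s,t]$, then $t-s\le CK(K+X_t-X_s)$.
\item[(b)] For $z\in\Omega_t$, we have $f_t(z)\le C\exp\big(-c(j(z)/R_t)^{1/7}\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each vertex with $\ell\le X_s$ is at bounded distance from $\Omega_s^c$. Hence $f_{s+1}\ge c$ on $\Omega_{s+1}\cap\{\ell\le X_s\}$, and this set has mass at most $CK$. Therefore
\[
\int_{s+1}^tJ\le D_t+m(\Omega_{s+1}\setminus\Omega_t)\le CK+X_t-X_s .
\]
Now (a) follows from Lemma~\ref{lem:pot}(c).

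For (b), write $R=R_t$ and assume $j(z)\ge R$. On $[s,t]$ we have $D\le R+(X_t-X_s)^{6/7}$. Suppose that the walk in \eqref{eq:u} is in $\Omega_s^c$ at time $t-s$, and let $a=j(z)+X_t-X_s$. The walk has moved at least $a$ layers, and by (a) it has done so in time at most $C(R+a^{6/7})a$. For $a$ in a given dyadic range, this has probability at most $C\exp(-c(a/R)^{1/7})$. Sum over the ranges with $a\ge j(z)$.
\end{proof}

In the time intervals considered below, the advance, the duration, $\sup D$, $\sum|b|$ and $\sum V^2$ have all their moments bounded by powers of $L$. This follows from the exponential tails of cycles and Lemma~\ref{lem:tail}(a). Events whose complement holds w.o.p.\ can therefore be ignored in expectations.

\begin{lem}\label{lem:onesided}
Let $\lambda\ge\nu$ and $\eps>0$. W.o.p., $D_t-D_s\le\eps(X_t-X_s)+\Lambda$ for all $s\le t$.
\end{lem}

\begin{proof}
For $k\ge1$ let $D^{(k)}=\sum_{\ell>X+k}mf$. It increases at rate $I_{X+k}\le J$, and it loses one layer whenever $X$ advances. We claim that, over a cycle started with flux $J_0$,
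\begin{equation}\label{eq:far}
\E[\Delta D^{(k)}]\le C\min\Big(1,\ kJ_0,\ \frac1{kJ_0^2}\Big).
\end{equation}
The first bound holds because $\Delta D^{(k)}\le\int J$.

For the second, note that $u\le C(k+\xi)J_0$ on each lost layer. Hence
\[
\Delta D^{(k)}\le\int J-\xi+C\xi(k+\xi)J_0 .
\]
Since $\int J-\xi\le\Delta D$, the bound follows from \eqref{eq:cycle}.

For the third, Lemma~\ref{lem:pot}(a) shows that $u\ge cJ_0$ on $\Omega$ at the start of the cycle. At time $r$ later, \eqref{eq:walk} gives $u\ge cJ_0(1+r)^{-1/2}$ on layer $X+1$, and so $J\ge cJ_0(1+r)^{-1/2}$. The duration of the cycle is thus at most $C(1+J_0^{-1}\int J)^2$, which has mean at most $C/J_0^2$. Since $I_{X+k}\le C/k$ by Lemma~\ref{lem:pot}(b), this proves \eqref{eq:far}.

Let $k_i=2^{3^i}$. At most one $k_i$ lies between $1/J_0$ and $1/J_0^2$. The sum of the right side of \eqref{eq:far} over all the $k_i$ is therefore bounded, uniformly in $J_0$. Consequently $\bar D=\frac1n\sum_{i\le n}D^{(k_i)}$ has mean increment at most $C/n$ per cycle, and we choose $n$ so that $C/n\le\eps/2$. Its increments have uniform exponential tails. By the exponential Chebyshev inequality, w.o.p.\ $\bar D$ increases by at most $\eps N+\Lambda$ over any $N$ consecutive cycles. Finally, $|D-\bar D|\le k_n$ at renewal times, and $D$ varies by at most $\Lambda$ within a cycle.
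\end{proof}

\section{Regularity of the profile}\label{sec:reg}

\subsection{The entropy inequality}
This subsection is deterministic. Fix a large $L$ and assume $w\le\log^3L$. Put
\[
q=1/L,\qquad y=h-X,\qquad f_*=e^{-qy},\qquad g=\sqrt f,
\]
with $f=g=1$ off $\Omega$. Let $E$ be the set of edges with both endpoints in layers $\ge X$, and let $\bar g$ be the average of $g$ over the endpoints of an edge. Define
\[
M=\sum_\Omega myf,\qquad \cK=\sum_\Omega m(f\log f-f)+qM+L,\qquad \cD=\sum_{e\in E}c_e\big(2\nabla g+q\bar g\nabla h\big)^2 .
\]
Since $\sum_\Omega mf_*=L+O(\Lambda)$, the quantity $\cK$ is a relative entropy:
\begin{equation}\label{eq:rel}
\cK=\sum_\Omega m\Big(f\log\frac f{f_*}-f+f_*\Big)+O(\Lambda).
\end{equation}
Each bracket lies between $(g-\sqrt{f_*})^2$ and $C|f-f_*|(1+qj)$.

\begin{lem}\label{lem:entropy}
Suppose that $|D/L-1|\le\eps\le1/2$ and $w\le\log^3L$ on $[s,t]$. With $\Delta X=X_t-X_s$,
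\begin{align}
M_t-M_s&=t-s-\int_s^tD\,dX+O\big(\Lambda(L+\Delta X)\big),\label{eq:moment}\\
\cK_t+\frac12\int_s^t\cD&\le\cK_s+C(\eps+\Lambda q)(L+\Delta X).\label{eq:entropy}
\end{align}
\end{lem}

\begin{proof}
The total mass removed from $\Omega$ is at most $\Delta X+\Lambda$, and so $\int J\le C(L+\Delta X)$. Since $h$ is harmonic and $u$ goes from $0$ to $1$, we have $\sum_ec_e\nabla h\nabla u=\bar c=1$, summed over all edges. Summation by parts gives $\dot M=1+O(\Lambda J)$, where the error comes from the vertices of $\Omega^c$ adjacent to $\Omega$. Removed vertices have $|y|\le\Lambda$, and each advance of $X$ lowers $y$ by one. This proves \eqref{eq:moment}.

Let $H=\sum_\Omega m(f\log f-f)$. Its jumps are at most the removed mass, since $f\log f-f\ge-1$. Between attachments,
\[
\dot H=-\sum_ec_e\nabla f\,\nabla\log f\le-4\sum_Ec_e(\nabla g)^2
=-\cD+2q\sum_Ec_e\nabla f\nabla h+q^2\sum_Ec_e\bar g^2(\nabla h)^2 .
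\]
By Lemma~\ref{lem:pot}(b), the edges outside $E$ contribute $O(\Lambda J)$ to $\sum c_e\nabla h\nabla u$. So the middle term is $-2q+O(\Lambda qJ)$.

For the last term, $\bar g^2$ is at most the average of $f$ over the edge. The weights $c_e(\nabla h)^2$ and the masses both sum to one per period. Comparing values of $f$ in consecutive layers, we obtain
\[
\sum_Ec_e\bar g^2(\nabla h)^2\le D+C+C\sum_E|\nabla f| .
\]
Moreover $\nabla f=\bar g\,(2\nabla g+q\bar g\nabla h)-q\bar g^2\nabla h$ and $\sum_E\bar g^2\le CL$. By Cauchy--Schwarz, $\sum_E|\nabla f|\le C\sqrt{L\cD}+C$. Altogether,
\[
\dot H\le-\tfrac12\cD-q(1-\eps)+Cq^2+\Lambda qJ .
\]
Integrate, and add $q$ times \eqref{eq:moment}. The terms $\pm q(t-s)$ cancel, and so do the terms $\pm\Delta X$. By Lemma~\ref{lem:tail}(a), $q(t-s)\le C(L+\Delta X)$, and \eqref{eq:entropy} follows.
\end{proof}

\begin{lem}\label{lem:static}
Let $\eta>0$ be small and $L$ sufficiently large.
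\begin{enumerate}
\item[(a)] If $1\le j(z)\le L^2$, then $|g(z)-\sqrt{f_*(z)}|\le C\big(q+\sqrt{j(z)\cD}\big)$.
\item[(b)] There is $\eta'=\eta'(\eta)>0$ such that $R\le10L$ and $\cD\le\eta'q$ imply $\cK\le\eta L$.
\item[(c)] If $\cK\le\eta L$, then $u(z)\le C\eta^{1/3}$ whenever $1\le j(z)\le\eta^{1/3}L$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a simple path of length $O(j(z))$ from a vertex of $\Omega^c$ in layer $X$ to $z$, using only layers $X$ to $\ell(z)$. For an edge from $a$ to $a'$, let $\zeta=2\nabla g+q\bar g\nabla h$. Then $g(a')=g(a)e^{-q\nabla h/2}+O(|\zeta|+q^3)$. The path starts where $g=1$ and $y=O(1)$. Iterating and applying Cauchy--Schwarz gives (a).

For (b), use the upper bound on the terms of \eqref{eq:rel}. By Lemma~\ref{lem:tail}(b), the vertices with $j>AL$ contribute at most $\eta L/2$ if $A$ is large. The remaining ones are controlled by (a).

For (c), the lower bound on the terms of \eqref{eq:rel} gives a vertex with $\eta^{1/3}L\le j\le2\eta^{1/3}L$ and $|g-\sqrt{f_*}|\le C\eta^{1/3}$. At this vertex $u\le C\eta^{1/3}$. Now apply Lemma~\ref{lem:pot}(a).
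\end{proof}

\begin{lem}\label{lem:regularize}
For every $\eta>0$ there are $K$ and $\eps>0$ such that the following holds when $L=D_t$ is large. Suppose that $|D/L-1|\le\eps$, $R\le10L$ and $w\le\log^3L$ during the last $KL$ layers before time $t$. Then $\cK_t\le\eta L$.
\end{lem}

\begin{proof}
At the start of this period, Lemma~\ref{lem:tail}(b) gives $M\le CL^2$ and $\cK\le CL$. Since $M\ge-\Lambda$ always, \eqref{eq:moment} shows that the period lasts at least $KL^2/2$ if $K$ is large. By \eqref{eq:entropy}, it contains a time at which $\cD\le C(K^{-1}+\eps)q$. For $K$ large and $\eps$ small, Lemma~\ref{lem:static}(b) gives $\cK\le\eta L/2$ at that time. Applying \eqref{eq:entropy} again yields $\cK_t\le\eta L/2+C(\eps+\Lambda q)KL$. It remains to decrease $\eps$.
\end{proof}

\subsection{A pointwise bound on the flux}

\begin{lem}\label{lem:flux}
There are $\eta_1>0$ and deterministic times $t(r)\le r^2$ such that the following holds on the event \eqref{eq:typical}. If $1\le r\le L$ and $u_s\le\eta_1$ on $\{\ell\le X_s+r\}$, then $\|u_{s+t(r)}\|\le\Lambda/r$.
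\end{lem}

\begin{proof}
Suppose that $u_s\le\alpha(j+a)$, with $a\ge\log^3L$ and $\alpha a\le\eta_1$. We claim that
\begin{equation}\label{eq:improve}
u_{s+a^2}\le C_1\alpha\big(j+\max(C_1\alpha a^2,\log^3L)\big).
\end{equation}
Let $k=X_s+2a$. At time $s$, the sum of $mu$ over $\{\ell\le k\}$ is at most $C\alpha a^2$. As long as $X\le X_s+a$, Lemma~\ref{lem:pot} gives $I_k\le C\alpha$. Since $J=I_k+\mu(\{\ell\le k\})$, the integral of $J$ over the next $a^2$ time units is then at most $C\alpha a^2$. By \eqref{eq:typical} the front advances by at most $C\alpha a^2+\log^2L$. This is less than $a$ when $\eta_1$ is small, so the restriction $X\le X_s+a$ is never violated.

Next, $u_{s+a^2}(z)$ is at most the expectation of $u_s(W_{a^2})$ on the event that $W$ stays in $\{\ell>X_s-w_s\}$. Use optional stopping for $h(W)$ on the term $\alpha j$, and \eqref{eq:walk} on the term $\alpha a$. This gives $u_{s+a^2}(z)\le C\alpha((\ell(z)-X_s)_++w_s+1)$, which proves \eqref{eq:improve}.

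The hypothesis of the lemma gives $u_s\le\alpha_0(j+a_0)$ with $\alpha_0=1/r$ and $a_0=\eta_1r$. Iterate \eqref{eq:improve} with $\alpha_{i+1}=C_1\alpha_i$ and $a_{i+1}=C_1\alpha_ia_i^2$, as long as $a_i\ge\log^3L$. The quantity $C_1^2\alpha_ia_i$ is squared at each step. If $\eta_1\le1/(2C_1^2)$, the iteration therefore stops after $O(\log\log L)$ steps and takes total time $\sum a_i^2\le r^2$. At the end $\|u\|\le\Lambda/r$.
\end{proof}

Fix $\eta_0>0$ so small that the bound in Lemma~\ref{lem:static}(c), with $\eta=2\eta_0$, is at most $\eta_1$.

\begin{definition}
A renewal time is \emph{regular} if $R\le10D$ and $\cK\le\eta_0D$, where $\cK$ is computed with $L=D$.
\end{definition}

\section{The moments of the increment}\label{sec:moments}

\begin{prop}\label{prop:window}
Let $\lambda=\nu$. Start from a regular time with $D=L$, and stop at the first renewal time at which $X$ has advanced by at least $N=L^{6/5}$. W.o.p., the final time is regular, $|D-L|\le L^{7/10}$ throughout, and the elapsed time is $(1+o(1))LN$. Moreover, as $L\to\infty$,
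\[
\E[\Delta D]=\Big(\frac{\delta-1}2\kappa^2+o(1)\Big)\frac NL,\qquad \E[(\Delta D)^2]=(\kappa^2+o(1))N .
\]
\end{prop}

\begin{proof}
We measure time from the start. Except in the final sentences, all estimates are meant w.o.p.

\emph{Step 1: the profile stays regular.} Let $\tau$ be the final time, or the first time at which $|D-L|\ge L^{7/10}$ if that comes earlier. Lemma~\ref{lem:tail}(a) gives $\tau\le CLN$. Lemma~\ref{lem:entropy} with $\eps=2L^{-3/10}$ gives
\[
\cK\le2\eta_0L\ \text{ on }[0,\tau],\qquad \int_0^\tau\cD\le CL .
\]
Apply Lemma~\ref{lem:static}(c) at renewal times, and use that $u$ decreases in time. This shows that $u\le\eta_1$ on $\{\ell\le X+cL\}$ throughout $[0,\tau]$. Lemma~\ref{lem:flux}, with $r=\min(\sqrt t,cL)$, now yields
\begin{equation}\label{eq:fluxbound}
\|u_t\|+J_t\le\Lambda\big(q+(1+t)^{-1/2}\big),\qquad t\le\tau .
\end{equation}
By \eqref{eq:b}, the compensator of $\sum|b|$ is at most $\Lambda\int\|u\|^2\le\Lambda qN$, so $\sum|b|\le\Lambda qN$. Also $|\cM|\le\Lambda\sqrt N$. Lemma~\ref{lem:identity} thus gives $|D-L|\le\Lambda L^{3/5}$ on $[0,\tau]$, and $\tau$ is the final time.

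After $(10L)^{7/6}=o(N)$ layers, all values of the deficit from before time $0$ are forgotten. From then on $R\le2L$. By Lemma~\ref{lem:regularize}, $\tau$ is regular.

\emph{Step 2: near the front, $u$ is close to $qh_\Omega$.} Let $k=\lceil L^{14/15}\rceil$ and
\[
e_t=\max_{z\in\Omega,\ j(z)<k}\frac{|u(z)-qh_\Omega(z)|}{1+j(z)} .
\]
On layer $X+k$, Lemma~\ref{lem:static}(a) gives $|u-qh_\Omega|\le C(q^2k^2+\sqrt{k\cD})$. In $\Omega\cap\{\ell<X+k\}$, the function $u-qh_\Omega$ is the harmonic extension of these values plus the Green potential of $\mu$. The walk from $z$ reaches layer $X+k$ before $\Omega^c$ with probability at most $Ch_\Omega(z)/k$. Therefore
\[
e_t\le C\Big(q^2k+\sqrt{\cD/k}+\mu(\{\ell<X+k\})\Big).
\]
Recall that $\mu=-m\,\partial_tu$. The time integral of the last term is thus at most the sum of $m(z)u(z)$ over all vertices, each taken at the moment it enters the region $\{\ell<X+k\}$. By \eqref{eq:fluxbound} and \eqref{eq:typical}, at most $\Lambda L$ layers have entered by time $L^2$. Those entering later have $u\le\Lambda qk$. Using Cauchy--Schwarz for the middle term, we get
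\begin{equation}\label{eq:error}
\int_0^\tau e_t\,dt\le\Lambda\Big(\tau q^2k+\sqrt{\tau L/k}+L+Nqk\Big)\le\Lambda NL^{-1/15}.
\end{equation}

\emph{Step 3: averaging.} Let $n$ be the number of attachments, and let $\phi$ be as in \eqref{eq:poisson}. The compensator of $\sum\hat\phi$ equals
\[
\nu\int_0^\tau\sum_xc_\Omega(x)\big(u(x)-qh_\Omega(x)\big)\hat\phi(\Omega,x)\,dt ,
\]
which is $o(N)$ by \eqref{eq:error}. The terms involving $\psi$ telescope, so $\sum\phi=\langle\phi\rangle n+o(N)$. Taking $\phi=m(\Omega\setminus\Omega^x)$, whose mean is $1/\nu$, gives $n=\nu N+o(N)$. Hence
\[
\sum V^2=\sigma^2\nu N+o(N),\qquad \sum\phi_0=\beta\nu N+o(N).
\]
Since $n=\nu\int J+o(N)$ and $J=q+O(\Lambda e_t)$, we also obtain $\tau=(1+o(1))LN$.

By \eqref{eq:U}, $b=q\phi_0+O(\Lambda e_t+\Lambda e^{-ck})$. The sum of $e_t$ over the attachments has compensator $\nu\int Je_t\,dt$. Up to time $L^2$, this is at most $\Lambda$ by \eqref{eq:fluxbound}, because $e_t\le\|u_t\|+Cq$. Afterwards it is at most $\Lambda q\int e_t\,dt$. Both bounds are $o(qN)$, so $\sum b=(\nu\beta+o(1))N/L$.

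Finally, $\Delta D=-\Delta\cM/\nu+\sum b+O(1)$, with $\E\Delta\cM=0$ and $\E(\Delta\cM)^2=\E\sum V^2$. The formulas follow because $\kappa^2=\sigma^2/\nu$ and $\nu\beta=(\delta-1)\kappa^2/2$.
\end{proof}

\section{Multi-scale analysis and the scaling limit}\label{sec:multi}

Until Section~\ref{sec:off} we assume $\lambda=\nu$.

\subsection{Return to regularity}

\begin{lem}\label{lem:recover}
Start from a renewal time with $R=L$. Stop at the first later renewal time that is regular with $D\ge L/4$, or at which $X$ has advanced by at least $L^{6/5}$. W.o.p., $R\le2L$ throughout, and the final time either is regular with $D\ge L/4$ or has $R\le L/2$.
\end{lem}

\begin{proof}
Take $K,\eps$ from Lemma~\ref{lem:regularize} with $\eta=\eta_0$, and let $B\ge12/\eps$ be an integer. By Lemma~\ref{lem:onesided}, w.o.p.\ $D$ never increases by more than $L/B$ while $X$ advances by $3BKL$. In particular $D\le2L$ during the first $3BKL$ layers.

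If $D<L/2$ from then on, the larger values are forgotten within $(2L)^{7/6}=o(L^{6/5})$ further layers, and we are done.

Otherwise, let $t$ be the first time after the first $3BKL$ layers at which $D\ge L/2$. Then $R\le2L$ up to time $t$, and $L/3\le D\le2L$ during the last $3BKL$ layers before $t$. Split these into $B$ pieces of $3KL$ layers. In one of the pieces, the net decrease of $D$ is at most $2L/B$. Its oscillation there is then at most $4L/B$. By Lemma~\ref{lem:regularize}, the last renewal time in this piece is regular. So we stop before time $t$.
\end{proof}

\subsection{Lyapunov functions}
Fix a large $L_0$, and call a renewal time \emph{good} if it is regular and $D\ge L_0$. We divide the process into steps, each running from one renewal time to another.
\begin{itemize}
\item From a good time we make a \emph{regular step}, as in Proposition~\ref{prop:window}.
\item From any other time with $R\ge10L_0$ we make a \emph{recovery step}, as in Lemma~\ref{lem:recover}. Such a time is not regular.
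\item From the remaining times we make a \emph{small step}, consisting of $\lceil KL_1\rceil+1$ cycles. Here $L_1=20L_0$, and $K$ is the constant of Lemma~\ref{lem:regularize} for $\eta=\eta_0/2$, doubled.
\end{itemize}

A small step ends at a good time with $D\ge L_1-1$, with probability bounded below. To see this, require in each cycle that nothing is attached while $D<L_1$, and that exactly one layer is then filled before $\int J$ increases by $1/(2KL_1)$. This has probability bounded below, by the proof of Lemma~\ref{lem:renew}. On this event $|D-L_1|\le1$ from the first attachment on, and Lemma~\ref{lem:regularize} applies.

Below, expectations for a step are conditional on the past, $R$ and $D$ denote the values at its start, and constants may depend on $L_0$. Let $R'$ be the final value of $R$. By Lemma~\ref{lem:tail}(a), every step satisfies
\begin{equation}\label{eq:step}
\E[\Delta X]\le CR^{6/5},\qquad\E[\Delta t]\le CR^{11/5},\qquad\E[(R')^A]\le C_AR^A\quad\text{for all }A\ge1 .
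\end{equation}
For $p>1$ and a small $\eps_p>0$, define
\[
\Phi_p=\begin{cases}D^p&\text{at regular times},\\(4R)^p&\text{otherwise},\end{cases}\qquad\qquad
\Psi_p=\begin{cases}D^p-L_0^p&\text{at good times},\\-\eps_pR^2&\text{otherwise}.\end{cases}
\]
Taylor's formula and Proposition~\ref{prop:window} give, in a regular step,
\begin{equation}\label{eq:taylor}
\E[\Delta\Phi_p]=\Big(\frac{\kappa^2}2\,p\,(p+\delta-2)+o(1)\Big)D^{p-4/5},\qquad D\to\infty .
\end{equation}
In a recovery step, Lemma~\ref{lem:recover} gives $\E[\Delta\Phi_p]\le-cR^p$. In a small step, $\E[\Delta\Phi_p]\le C$. Thus, for $L_0$ large,
\begin{equation}\label{eq:super}
\E[\Delta\Phi_p]\le C-cR^{p-4/5}\qquad\text{in every step, if }p<2-\delta .
\end{equation}
If instead $p>2-\delta$, take $L_0$ large and then $\eps_p$ small. We obtain
\begin{equation}\label{eq:sub}
\E[\Delta\Psi_p]\ge\begin{cases}cD^{p-4/5}&\text{in a regular step},\\cR^2&\text{in the other steps}.\end{cases}
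\end{equation}
The first line follows from \eqref{eq:taylor}, since ending at a regular time with $D<L_0$ costs only $O(\eps_pL_0^2)$. The second follows from Lemma~\ref{lem:recover} and from the chance that a small step ends at a good time.

Let $R_i$ denote the value of $R$ after $i$ steps. Each step advances by at least one layer.

\subsection{Proof of Theorem~\ref{thm:main} at the critical density}

\begin{proof}[Lower bound for $\delta\le0$]
Take $p\in(1,3]$ with $p<2-\delta$. Let $n\le\lceil x\rceil$ be the number of steps needed to reach layer $x$. By \eqref{eq:super}, optional stopping and $\Phi_p\ge(R/10)^p$,
\[
\E\sum_{i<n}R_i^{p-4/5}\le Cx,\qquad\PP\Big(\max_{i\le n}R_i\ge Ax^{1/p}\Big)\le CA^{-p}.
\]
By \eqref{eq:step}, step $i$ has mean duration at most $CR_i^{3-p}R_i^{p-4/5}$. If $\delta<-1$ we may take $p=3$, and then $\E\,T(x)\le Cx$. This proves part (3).

In general, the steps with $R_i\le Ax^{1/p}$ have total mean duration at most $CA^{3-p}x^{3/p}$. Hence $T(x)/x^{3/p}$ is tight. Letting $p\nearrow2-\delta$ gives the lower bound in part (2).
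\end{proof}

\begin{proof}[Upper bound for $-1\le\delta\le0$]
For $\delta=-1$ it suffices that $X_t=O(t)$. Otherwise take $2-\delta<p\le3$. Since $p>2$, \eqref{eq:step} and \eqref{eq:sub} give $\E[\Delta\Psi_p]\ge c\,\E[\Delta X]$ in every step. We also have
\[
\E[\Delta\Phi_3]\le C\,\E[\Delta t\wedge R^{11/5}].
\]
For regular steps this follows from \eqref{eq:taylor} and Proposition~\ref{prop:window}. For recovery steps the left side is negative. For small steps it holds because the attachment rate of a flat front is bounded.

Stop when the truncated durations $\Delta t\wedge R^{11/5}$ sum to at least $t$, or when $R^{11/5}\ge t$. Their sum is then at most $2t$, so optional stopping gives $\E\Phi_3\le Ct$. In particular, the second alternative has probability $O(t^{-4/11})$. Under the first, the stopping time is at least $t$. Finally, at the stopping time,
\[
c\,\E X\le C+\E\Psi_p\le C+(\E\Phi_3)^{p/3}\le Ct^{p/3}.
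\]
Here we first stop after a bounded number of steps, and then use monotone convergence. Thus $X_t/t^{p/3}$ is tight. Letting $p\searrow2-\delta$ completes part (2).
\end{proof}

\begin{proof}[The scaling limit for $\delta>0$]
Fix $p\in(1,2)$ with $p>2-\delta$, and a large $A$. Stop after the first step at whose end $X\ge Ax$ or $R\ge A\sqrt x$. There are at most $Ax+1$ steps. The last bound in \eqref{eq:step} therefore shows that the final value of $R$ satisfies $\E R^p\le x^{p/2+o(1)}=o(x)$. Hence the final value of $\Psi_p$ has expectation at most $o(x)$.

For fixed $K'$, call a step \emph{exceptional} unless it is regular with $D\ge K'$. By \eqref{eq:sub}, the expected sum of $R_i^2$ over exceptional steps is $o(x)$. By \eqref{eq:step}, these steps contribute in expectation $o(x)$ to the advance and to the total variation of $\Phi_2$. They contribute $o(x^2)$ to its quadratic variation and $o(x^{3/2})$ to the elapsed time.

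For the other steps, let $N=D^{6/5}$. Proposition~\ref{prop:window} gives, with errors that are small when $K'$ is large,
\[
\E[\Delta\Phi_2]=(\delta\kappa^2+o(1))N,\qquad\E[(\Delta\Phi_2)^2]=(4\kappa^2+o(1))\Phi_2N .
\]
It also gives $\Delta X=(1+o(1))N$ and $\Delta t=(1+o(1))\sqrt{\Phi_2}\,N$ in conditional $L^1$. Finally, $\E[(\Delta\Phi_2)^4]\le CD^{27/5}N$. The sum of these fourth moments has expectation $o(x^4)$, so the jumps of $\Phi_2/x$ are negligible.

Let $Z_x(v)$ be the value of $\Phi_2/(\kappa^2x)$ at the first endpoint of a step with $X\ge xv$. Let $x\to\infty$ and then $K'\to\infty$. Until $Z_x$ leaves a bounded set, its compensator is asymptotic to $\delta v$, and its predictable quadratic variation to $4\int_0^vZ_x$. The jumps of all three processes are negligible. These are the hypotheses of the diffusion approximation \cite[Theorem 7.4.1]{EK}, which also requires continuous coefficients and a well-posed limiting martingale problem. The equation $dZ=\delta\,dv+2\sqrt{Z_+}\,dB$ has these properties, and its solution from $0$ is $\rho^2$. So $Z_x$ converges to $\rho^2$.

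Summing the durations of the steps, we conclude that $x^{-3/2}T(xv)$ converges in distribution to $\kappa\int_0^v\rho$, locally uniformly in $v$. This limit is continuous, strictly increasing and unbounded. The inverse functions therefore converge, and taking $x=t^{2/3}$ proves part (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} away from the critical density}\label{sec:off}

\begin{proof}[The case $\lambda>\nu$]
Repeat the proof of Lemma~\ref{lem:recover} with a small $\eta$, without stopping at regular times. Consider the last quarter of the piece found there. By Lemmas~\ref{lem:regularize} and~\ref{lem:static}(c), $J\le C\eta^{1/3}$ at all its renewal times. By \eqref{eq:cycle}, every cycle with such a flux has $\E[\Delta D+c\xi]\le-c$. So w.o.p.\ $D$ drops by $cKL$ in this quarter. For large $B$, this contradicts the oscillation bound $4L/B$.

Hence w.o.p.\ $R$ is halved after $R^{6/5}$ layers. Using only steps of this length, we have $\E[\Delta R^3]\le C-cR^3$ and $\E[\Delta t]\le CR^{11/5}$. Optional stopping gives $\E\,T(x)\le Cx$.
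\end{proof}

\begin{proof}[The case $\lambda<\nu$]
By \eqref{eq:cycle}, there is $\eta>0$ such that $\E[\Delta D-c\xi]\ge c$ for cycles started with flux at most $\eta$. From a renewal time, make the following trial, with time measured from its start. First require that nothing is attached for a long time $t_0$. This has probability bounded below, and it leaves a flux below $\eta$.

Let $t_1,t_2,\dots$ be the subsequent renewal times, and put $B_n=B\log(n+2)$. Until the first $t_n$ at which the flux exceeds $\eta$, require that the $n$-th cycle has $\xi\le B_n$ and that
\[
D_{t_n}-D_{t_i}\ge c(X_{t_n}-X_{t_i})-B_n\qquad\text{for all }i<n .
\]
For large $B$, not depending on $t_0$, exponential tails show that all of this holds with probability at least $1/2$.

On the other hand, \eqref{eq:u} and reversibility give $D_t-D_s\le C(1+\sqrt{t-s})$ whenever the front is flat at time $t$. So, while the requirements hold,
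\[
X_{t_n}-X_{t_n-r}\le C(\sqrt r+B_n)\qquad\text{for all }r\le t_n .
\]
In particular $n\le Ct_n$, and $B_n/\sqrt{t_n}\to0$ uniformly as $t_0\to\infty$. To survive in \eqref{eq:u}, a walk started next to the front must stay to the right of $X_{t_n}-C(\sqrt r+B_n)$ for all $r\le t_n$. By the invariance principle and the law of the iterated logarithm at zero, this has probability tending to $0$ as $t_0\to\infty$. Thus, for large $t_0$, the flux never exceeds $\eta$ at a time $t_n$.

A successful trial therefore lasts forever and gives $X_t=O(\sqrt t)$. A trial that fails does so at a stopping time, and we start another at the next renewal time. Almost surely some trial succeeds.
\end{proof}

\section{Networks of negative dimension}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Take vertices $v_i$, $i\in\Z$. Join $v_{i-1}$ to $v_i$ by $k$ \emph{long arms}, which are paths with three edges, and by one \emph{short arm}, a path with two edges and midpoint $o_i$. All conductances equal one. Layer $i$ consists of $v_i$ and the interior vertices of these arms. We may also attach leaves to each $v_i$ and $o_i$, in the same layer. The graph is planar.

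The DLA chain does not depend on the masses or the leaves. Indeed, a leaf leaves $\Omega$ together with its neighbor and is never attached. Each cycle crosses one layer and ends when $v_i$ is attached. By periodicity, \eqref{eq:constants} becomes a weighted average over one layer:
\begin{equation}\label{eq:average}
\delta=\sum_z\frac{m(z)}{\bar m}\,\delta_z,\qquad\delta_z=1+\frac{2\nu}{\sigma^2}\,\E\sum_nh_{\Omega_n}(z)\big(U_{\Omega_n}(z)-U_{\Omega_{n+1}}(z)\big).
\end{equation}
Here $(\Omega_n)$ is the DLA chain and $z$ ranges over a layer $i\ge2$. A leaf has the same $\delta_z$ as its neighbor. We will show that $\delta_{v_i}>1$, and that $\delta_{o_i}\to-\infty$ as $k\to\infty$. Varying the masses then gives every $\delta\le1$. For simple random walk, varying the numbers of leaves at $v_i$ and $o_i$ gives a dense set of values.

During the cycle in layer $i$, the function $U_\Omega$ is constant from $v_i$ onwards, and so equals $1$ there. Thus $U_\Omega(v_i)=1$ until $v_i$ is attached, and $\delta_{v_i}>1$.

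To study $o_i$, embed the cycle in continuous time. The current through an arm with $r$ remaining edges is proportional to $1/r$. So we may let the arms grow independently, each at rate $1/r$, until one of them is complete. The total rate lies in $[k/3,k+1]$. A long arm is complete by time $s\le1$ with probability of order $s^3$. The first completion time $\tau$ of a long arm is therefore of order $k^{-1/3}$, with all moments. If $\mathcal N$ is the number of steps in the cycle, then
\[
\nu=\E\mathcal N\asymp k^{2/3},\qquad\E\mathcal N^2\le Ck^{4/3}.
\]
Within a cycle, $V(\Omega,x)$ is the drop in the expected number of remaining steps. So the terms $V-1$ are martingale increments that sum to $\nu-\mathcal N$. It follows that $\sigma^2=1+\mathrm{Var}(\mathcal N)/\nu\le C\nu$.

Attaching $o_i$ can only end the cycle sooner, and the short arm then makes at most one more step. Hence $V(\Omega,o_i)\ge-1$ at all times. At the start of the cycle we can say more. Attaching $o_i$ changes the completion time of the short arm from $E_1+E_2$ to $E_2$, where $E_1,E_2$ are independent exponential variables of rates $1/2$ and $1$. Therefore
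\[
V(\Omega,o_i)\ge\frac k3\,\E\big[\tau\wedge(E_1+E_2)-\tau\wedge E_2\big]-1\ge ck^{1/3}-1 .
\]
The last bound comes from the event $\{E_2\le k^{-1/3},\ \tau\ge2k^{-1/3},\ E_1\ge1\}$.

Let $U_0,U_1,\dots$ and $h_0\ge h_1\ge\cdots$ be the successive values of $U_\Omega(o_i)$ and $h_\Omega(o_i)$ during the cycle. While $o_i\in\Omega$, we have $U_n=\frac12(V(\Omega,o_i)+1)$. So $U_n\ge0$ for all $n$, and $U_0\ge ck^{1/3}$.

Before the cycle, $U_\Omega(o_i)=1$. Let $h_{-1}$ be the value of $h_\Omega(o_i)$ just before $v_{i-1}$ is attached. At that moment the effective conductance from $v_{i-1}$ to the aggregate is between $\bar c=k/3+1/2$ and $k+1\le3\bar c$. Hence $h_{-1}-h_0=h_\Omega(v_{i-1})\in[1/3,1]$, while $h_0=1/2$. Summing by parts, the sum in \eqref{eq:average} for $z=o_i$ equals
\[
h_{-1}-\sum_{n\ge0}U_n(h_{n-1}-h_n)\le\frac32-\frac{U_0}3\le\frac32-ck^{1/3}.
\]
Since $\nu/\sigma^2\ge c$, this shows that $\delta_{o_i}\to-\infty$.
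\end{proof}

\end{document}
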